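\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}
\newcommand\e{\varepsilon}
\renewcommand\d{\partial}
\renewcommand\l{\lambda}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\cU{\mathcal U}\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}\newcommand\cI{\mathcal I}
\newcommand\fn{\mathfrak n}
\newcommand\bmin{b_{\min}}\newcommand\bmax{b_{\max}}
\newcommand\be{\begin{equation}}\newcommand\ee{\end{equation}}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{ass}[defi]{Assumption}

\begin{document}

\title{Resonances, localization and global existence for Klein-Gordon systems with arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
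This paper is concerned with the effect of resonances on small solutions of quasilinear Klein-Gordon systems in three space dimensions. Each component has its own mass and its own constant Lorentzian metric, and no transparency, isotropy or genericity condition is imposed. We prove that data which are small in a Sobolev space with weight $\jb x^s$, $s>1/2$, always generate global solutions, and that these solutions scatter. The exponent is optimal: for $s<1/2$, we show on an example that the resonant instability of geometric optics leads to finite-time blow-up from arbitrarily small data.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study small solutions of coupled Klein-Gordon equations in $\R^{1+3}$. These are basic models for wave interactions in dispersive media, and their resonances have been examined from two sides. In nonlinear geometric optics, resonances amplify perturbations of wave trains. In the small data theory of dispersive equations, they are the main obstacle to proofs of global existence.

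The equations that we consider are
\be\label{kg}
\big(g_j^{\mu\nu}\d_\mu\d_\nu+m_j^2\big)u_j=F_j:=\sum_{k=1}^J G_{jk}^{\mu a}(u,\d u)\,\d_\mu\d_a u_k+H_j(u,\d u),\qquad 1\le j\le J,
\ee
with data
\be\label{data}
(u,\d_tu)(0,x)=(u^0,u^1)(x),\qquad x\in\R^3.
\ee
Here $u$ takes values in $\R^J$ and $\d=(\d_0,\dots,\d_3)=(\d_t,\nabla)$. The indices $\mu,\nu$ are summed from $0$ to $3$, and $a$ is summed from $1$ to $3$.

If $\l_1,\l_2,\l_3$ are branches of the dispersion relation, a resonance is a zero of
\be\label{Omega}
\Omega(\xi_1,\xi_2):=\l_3(\xi_1+\xi_2)-\l_1(\xi_1)-\l_2(\xi_2).
\ee
Lu and Texier \cite{LT} showed that resonances can destabilize WKB solutions, and Lu \cite{Lu} showed that this may happen through harmonics which are absent from the data. The introduction of \cite{Lu} asks whether such instabilities can be converted into the failure of global existence for dispersive equations.

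For the class \eqref{kg} we answer this question in terms of the spatial decay of the data, measured by a weight $\jb x^s$ in a Sobolev norm. {\it If $s>1/2$, then small solutions are global, whatever the resonances} (Theorem \ref{th:global}). {\it If $s<1/2$, then a resonance can make arbitrarily small solutions blow up} (Theorem \ref{th:blow}). The first statement is the main result. It was known for isotropic operators and more strongly localized data, as a consequence of a detailed analysis of the resonant sets \cite{Ger,IP,Deng}. Our proof does not compute these sets.

\subsection{Klein-Gordon systems}

The only hypothesis is the following.

\begin{ass}\label{ass}
The masses $m_j$ are positive. The matrices $g_j$ are real, constant and symmetric, with $g_j^{00}=1$ and $(-g_j^{aa'})_{1\le a,a'\le3}$ positive definite. The functions $G$ and $H$ are real and smooth, and
$$G(0)=0,\qquad H(0)=0,\qquad dH(0)=0,\qquad G^{\mu a}_{jk}=G^{\mu a}_{kj}.$$
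\end{ass}

Thus the $g_j$ are arbitrary Lorentzian metrics which share a time function and a timelike direction. Their light cones may coincide, be nested, cross or be tangent. In general, translations are the only continuous symmetries of the linear system. The symmetry of $G$ is the usual condition for energy estimates. The {\it isotropic} case is the one in which the operators are $\d_t^2-c_j^2\Delta+m_j^2$.

\subsection{Structure of the paper}

Section \ref{sec:background} recalls earlier results, and Section \ref{sec:compare} explains our approach. The theorems are stated in Section \ref{sec:results}. Global existence is proved in Section \ref{sec:global} and blow-up in Section \ref{sec:blow}. Appendix \ref{app:lin} contains linear and bilinear estimates for localized waves. Appendix \ref{app:int} contains the bounds for the interaction of two waves, on which Section \ref{sec:global} rests.

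\subsection{Background}\label{sec:background}

\subsubsection{Transparency and instability}

Joly, M\'etivier and Rauch \cite{JMR} distinguished two compatibility conditions for a quadratic nonlinearity. Weak transparency bears on the harmonics of a carrier wave, and allows for the construction of WKB solutions. Strong transparency requires the interaction coefficients to vanish at all resonances with the carrier, and leads to stability.

Suppose that strong transparency fails, and take the wavelength as the unit of length. By \cite{LT}, under a sign condition, a wave of amplitude $\delta$ amplifies suitable perturbations by a factor $e^{c\delta t}$, and the WKB approximation is lost in time $O(\delta^{-1}|\ln\delta|)$. The waves in \cite{LT,Lu} have width $\delta^{-2}$, so that they are not small in $L^2$. These articles do not show blow-up.

\subsubsection{Global solutions}

For a single equation in three dimensions, small localized solutions are global by the theorems of Klainerman \cite{Kl} and Shatah \cite{Sh}. Different speeds destroy Lorentz invariance and create resonances, so that neither proof applies to systems in general.

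Using the space-time resonance method of Germain, Masmoudi and Shatah \cite{GMS}, Germain \cite{Ger} treated semilinear systems with two speeds, under a separation condition on the resonances. Ionescu and Pausader \cite{IP} treated quasilinear systems under nondegeneracy conditions on the speeds and masses. Deng \cite{Deng} removed these conditions. His is the closest result to ours. It concerns isotropic operators, and spherical symmetry is a main ingredient in its proof.

For particular systems no decay of the data is needed: see Schottdorf \cite{Sch} for semilinear systems with a common speed and nonresonant masses. In dimension two, Zhu \cite{Zhu} gave a system with degenerate speeds and masses and small solutions that blow up. For the three-dimensional Schr\"odinger equation with nonlinearity $|u|^2$, Ginibre and Hayashi \cite{GH} proved almost global existence for localized data, and Ikeda and Inui \cite{II} proved blow-up for slowly decaying data.

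\subsection{Resonances and localization}\label{sec:compare}

\subsubsection{A critical norm}

A wave packet of amplitude $\delta$ and width $R$ disperses in time $R^2$, while a resonance acts in time $\delta^{-1}$. The borderline case is $\delta R^2=1$. The weighted norm of the packet is $\delta R^{3/2+s}$, which singles out $s=1/2$. The same weight is critical for the quadratic Schr\"odinger equation; see \cite{NO,KMMV} for the use of critical weights in that context.

As in \cite{IP}, we cut the profile of the solution into pieces located at dyadic distances $b$ from the origin. We measure a piece by $z:=b^{1/2}\times(L^2\hbox{ norm})$. Two estimates show that this weak localization is enough.

First, a piece with $z=1$ generates a wave which is essentially $O(1)$ in $L^1([S,2S],L^\infty)$. This is the size required by energy estimates.

Second, two pieces with $b_1\le b_2$ which interact during $[S,2S]$ produce an output with
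\be\label{intro:z}
z_3\lesssim (b_1/b_2)^{1/2}z_1z_2.
\ee
The reason is that an output located far from the origin must cross the inputs transversally. The proof of \eqref{intro:z} uses no information on $\Omega$.

For the Schr\"odinger group, the two estimates are the images under the pseudo-conformal transformation of the endpoint Strichartz estimate \cite{KT} and of Bourgain's bilinear estimate \cite{Bou}. We prove them for unrelated dispersion relations by localizing along rays. Time-dependent profiles are handled with the quadratic variation, as in \cite{HHK}.

\subsubsection{Summation in time}

The bound \eqref{intro:z} does not decay with $S$. We propagate only a logarithmic gain, $z\le\e(\ln b)^{-A}$. If $b_1\ge S^\eta$, with $\eta$ small, then both inputs carry this gain, and the sum over dyadic $S$ converges. If $b_1\le S^\eta$ and $b_2\ge S^{2\eta}$, then \eqref{intro:z} gains a power of $S$.

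There remain the inputs with $b_1,b_2\le S^{2\eta}$. Here a single algebraic fact is needed (Lemma \ref{lem:omega}): either almost no ray is resonant, or all three waves travel together. This plays the role of weak transparency, and for \eqref{kg} it holds automatically.

\subsubsection{High frequencies}

Our estimates lose powers of the frequency. Since \eqref{intro:z} gains no power of $S$, these losses cannot be absorbed by interpolation with the energy. This matters when a high frequency meets a low one. Such an interaction can be resonant if two light cones cross, but then its output is spread along thin tubes. We record this in an auxiliary $L^{3/2}$ norm, which carries more derivatives than the main norm and pays for the loss.

\section{Description of the results}\label{sec:results}

\subsection{Notations}

We write $\jb x=(1+|x|^2)^{1/2}$, $D=-i\nabla$, $\Box=\d_t^2-\Delta$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^3)}$. Data are measured by
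$$\|(u^0,u^1)\|_{N,s}:=\|\jb x^su^0\|_{H^{N+1}}+\|\jb x^su^1\|_{H^N}.$$
Let $w_j:=(g_j^{0a})_{1\le a\le3}$ and $\Gamma_j:=w_j\otimes w_j-(g_j^{aa'})>0$. The operator in \eqref{kg} factors as $(\d_t+i\l_{j,+}(D))(\d_t+i\l_{j,-}(D))$, where
$$\l_{j,\pm}(\xi):=w_j\cdot\xi\pm\Lambda_j(\xi),\qquad \Lambda_j(\xi):=(m_j^2+\Gamma_j\xi\cdot\xi)^{1/2}.$$
Each branch $\l=\l_{j,\pm}$ satisfies $|\d^k\l|\le C^{|k|}k!$ for $|k|\ge1$, and
\be\label{symb}
c\jb\xi^{-3}\le\pm\nabla^2\l(\xi)\le C\jb\xi^{-1},\qquad |\l(\xi)-\xi\cdot\nabla\l(\xi)|=\frac{m_j^2}{\Lambda_j(\xi)}.
\ee
The group velocity $\nabla\l$ is a diffeomorphism of $\R^3$ onto the open ellipsoid
$$\{v:\ \Gamma_j^{-1}(v-w_j)\cdot(v-w_j)<1\}.$$

\subsection{Statement of the results}

\begin{theo}\label{th:global}
Under Assumption {\rm\ref{ass}}, there is an integer $N_0$ with the following property. For every $s>1/2$ there are $\e_0,C>0$ such that, if
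$$\e:=\|(u^0,u^1)\|_{N_0,s}\le\e_0,$$
then \eqref{kg}-\eqref{data} has a unique solution $u\in C^0([0,\infty),H^{N_0+1})\cap C^1([0,\infty),H^{N_0})$. There holds
\be\label{bounds}
\sup_{t\ge0}\|(u,\d u)(t)\|_{H^{N_0}}+\int_0^\infty\|(u,\d u)(t)\|_{W^{1,\infty}}\,dt\le C\e.
\ee
Moreover, there is a solution $u^+$ of the linear system, with $F=0$, such that $(u-u^+,\d(u-u^+))(t)\to0$ in $H^{N_0-1}$ as $t\to\infty$.
\end{theo}

For the second result, we consider complex $u_1,u_2$ and real $u_3$ solving
\be\label{ex}
\Box u_1+4u_1=0,\qquad \Box u_2+u_2=u_1\bar u_2,\qquad \Box u_3+u_3=u_3^2+|u_2|^2.
\ee
This is a system of five real equations which satisfies Assumption \ref{ass}.

\begin{theo}\label{th:blow}
Let $0\le s<1/2$ and $N\ge0$. There are data in $C_c^\infty$, with arbitrarily small norm $\|\cdot\|_{N,s}$, for which \eqref{ex} has no $C^2$ solution on $[0,\infty)\times\R^3$.
\end{theo}

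Two comments are in order.
\begin{itemize}
\item To our knowledge, Theorem \ref{th:global} is the first global result which allows arbitrary metrics. In the isotropic case it requires less localization than \cite{IP,Deng}. The number $N_0$ is large, and we have not tried to reduce it.
\item The exponent $1/2$ is optimal for the class \eqref{kg}, not for each of its members. The endpoint $s=1/2$ is left open. The data in Theorem \ref{th:blow} have amplitude $\delta$, and blow-up occurs in time $O(\delta^{-1}|\ln\delta|)$, which is the instability time of \cite{LT}.
\end{itemize}

\section{Proof of Theorem \ref{th:global}}\label{sec:global}

\subsection{Preparation}

\subsubsection{Diagonalization and local theory}

For $\alpha=(j,\pm)$, let $U_\alpha:=(\d_t+i\l_{j,\mp}(D))u_j$ and $F_\alpha:=F_j$. The {\it profile} $f_\alpha:=e^{it\l_\alpha(D)}U_\alpha$ solves
\be\label{profile}
\d_tf_\alpha=e^{it\l_\alpha(D)}F_\alpha.
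\ee
Let $\cU:=(u,\d u,\nabla\d u)$. Since $U_{j,-}-U_{j,+}=2i\Lambda_j(D)u_j$, each component of $\cU$ is a finite sum of terms $p(D)U_\alpha$, with $|\d^kp|\le C^{|k|+1}k!\jb\xi$. As long as $\cU$ is small, $F$ is a quadratic form in $\cU$ up to $O(|\cU|^3)$.

We use the classical local theory for symmetric second-order systems \cite{HKM,Hor}. Data which are small in $H^{N_0+1}\times H^{N_0}$ generate a unique local solution, which can be continued as long as $\|U\|_{H^{N_0}}$ remains small. The multiplier $\d_tu$ and Moser's inequalities give
\be\label{energy}
\begin{aligned}
\|U(t)\|_{H^{N_0}}&\le C\|U(0)\|_{H^{N_0}}\exp\Big(C\int_0^t\|\cU(t')\|_\infty\,dt'\Big),\\
\|F\|_{H^{N_0-1}}&\le C\|\cU\|_\infty\|U\|_{H^{N_0}}.
\end{aligned}
\ee
The same energy estimate with the weight $\jb x^s$ shows that $\jb x^sF$ is bounded in $H^{N_0-1}$ on compact subintervals of the interval of existence.

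\subsubsection{Space-frequency localization}

Fix a real $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{n\in\Z^3}\chi(\cdot-n)=1$ and $|\d^k\chi|\le C^{|k|+1}k!^2$. Let $P_n:=\chi(D-n)$. All frequency cut-offs below are taken in this Gevrey class.

The letters $b$ and $S$ denote dyadic numbers $\ge1$, and $\ell(b):=1+\log_2b$. Fix a smooth partition of unity $(\psi_b)$, with $\psi_1$ supported in $|x|\le2$ and $\psi_b$ supported in $b/2\le|x|\le2b$ for $b\ge2$. Dropping the index $\alpha$, we set
$$f_{n,b}:=\psi_bP_nf.$$
Given a time $T$ at which the solution exists, let $I_1:=[0,2]\cap[0,T]$, and $I_S:=[S,2S]\cap[0,T]$ for $S\ge2$. Space-time norms $L^rL^p$ are taken over $I_S\times\R^3$. For $h:I_S\to L^2$, let
$$\|h\|_V:=\|h\|_{L^\infty L^2}+\sup_{t_0<t_1<\dots}\Big(\sum_k\|h(t_{k+1})-h(t_k)\|_2^2\Big)^{1/2},$$
the supremum being over finite increasing sequences in $I_S$.

\begin{defi}
A {\rm wave} of frequency $n\in\Z^3$ is a function
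$$\phi(t)=e^{-it\l(D)}a(D)h(t),\qquad t\in I_S,$$
where $\l$ is one of the $\l_\alpha$, and $a$ is supported in $n+[-2,2]^3$ with $|\d^ka|\le C^{|k|+1}k!^2\jb n$. We call $h$ its profile. The wave has {\rm radius} $b$ if $h(t)$ is supported in $|x|\le2b$ for all $t$.
\end{defi}

Thus $p(D)U_\alpha$ is the sum over $(n,b)$ of waves of frequency $n$ and radius $b$, with profiles $f_{n,b}$. We let $L:=\ell(S)$, and denote by $\fn$ the largest $\jb n$ among the waves under consideration. We write
$$X\lesssim Y\qquad\hbox{for}\qquad X\le C(\fn L)^qY,$$
where $q$ is an {\it absolute} exponent. In particular, $q$ does not depend on the parameters $A,N,\sigma,N_0$ introduced below. The constants $C$ may depend on these parameters, but never on $\e$, $T$, $S$, $n$ or $b$.

The following lemma is proved in Appendix \ref{app:lin}.

\begin{lem}\label{lem:lin}
A wave of radius $b$ with continuous profile satisfies
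\begin{align}
\|\phi(t)\|_p&\lesssim S^{-3(\frac12-\frac1p)}\|h(t)\|_{p'},\qquad 2\le p\le\infty,\label{disp}\\
\|\phi\|_{L^2L^6}+\|\phi\|_{L^4L^3}&\lesssim\|h\|_V,\label{str}\\
\|\phi\|_{L^2L^\infty}&\lesssim\min\big(b^{3/2}S^{-1},\,b^{1/2}S^{-1/2},\,1\big)\|h\|_V.\label{sup}
\end{align}
\end{lem}

\subsubsection{The interaction of two waves}

Fix $C_0\ge1$ with $|\nabla\l_\alpha|\le C_0/100$ for all $\alpha$. For $i=1,2$, let $\phi_i$ be a wave with branch $\l_i$, frequency $n_i$, radius $b_i$ and continuous profile $h_i$. Given a third branch $\l_3$, and $n_3$, $b_3$, let
\be\label{defI}
\cI(t):=\psi_{b_3}P_{n_3}\int_{\min I_S}^te^{it'\l_3(D)}(\phi_1\phi_2)(t')\,dt'.
\ee
With $h_3:=\cI$, define for $i=1,2,3$
$$z_i:=b_i^{1/2}\|h_i\|_V,\qquad y_i:=\|h_i\|_{L^\infty L^{3/2}}.$$
By H\"older's inequality, $y_i\le Cz_i$. Let $\bmin:=\min(b_1,b_2)$ and $\bmax:=\max(b_1,b_2)$. The interaction is called {\it high-low} if $\jb{n_1}\ge K\jb{n_2}^3$, where $K$ is a large constant depending only on the branches.

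\begin{prop}\label{prop:int}
There are $\eta\in(0,10^{-3})$ and $\sigma_0,S_0>0$ such that the following holds whenever $S\ge S_0$, $b_3\le C_0S$ and $\fn\le S^{\sigma_0}$.
\begin{enumerate}
\item[\rm(i)] $z_3\lesssim\min\big((\bmin/\bmax)^{1/2},\,S^{3/4}(b_1b_2)^{-1/2}\big)\,z_1z_2$.
\item[\rm(ii)] If the interaction is high-low and $\bmax\le S$, then $z_3\lesssim(y_1z_1)^{1/2}z_2$.
\end{enumerate}
Suppose in addition that $z_i\le1$ and $\|\d_th_i\|_{L^2L^2}\le S^{-1/2}$ for $i=1,2$, and let $\kappa:=\eta/6$.
\begin{enumerate}
\item[\rm(iii)] If $\bmax\le S^{2\eta}$, then $z_3\lesssim S^{-\kappa}$.
\item[\rm(iv)] If the interaction is high-low and $S^\eta\le\bmin\le\bmax\le S^{1-\eta}$, then $y_3\lesssim S^{-\kappa}$.
\end{enumerate}
\end{prop}

The proof is the object of Appendix \ref{app:int}. We now fix an integer $q\ge1$ for which Lemma \ref{lem:lin} and Proposition \ref{prop:int} hold. We then choose, in this order,
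$$A:=q+4,\qquad N:=2q+6,\qquad \sigma:=\min\Big(\frac{\sigma_0}2,\frac{\kappa}{2(7N+q+6)}\Big),\qquad N_0\ge7N+10+\frac3\sigma.$$

\subsection{A priori bounds and decay}

Let $\e_1:=M\e$, where $M$ is a large constant and $\e_0$ is small depending on $M$. Assume that, for all $\alpha,n,b,S$ and all $t\le T$,
\begin{align}
\|U(t)\|_{H^{N_0}}&\le\e_1,\label{bE}\\
b^{1/2}\|f_{n,b}\|_{V(I_S)}&\le\e_1\jb n^{-6N}\ell(b)^{-A},\label{bZ}\\
\|f_{n,b}(t)\|_{3/2}&\le\e_1\jb n^{-7N}\ell(b)^{-A}.\label{bY}
\end{align}
At time zero there holds
\be\label{init}
\|f_{n,b}(0)\|_2\le C\e\,b^{-s}\jb n^{-N_0}.
\ee
On compact time intervals we have in the same way $\|\d_tf_{n,b}\|_2\le C_T\,b^{-s}\jb n^{1-N_0}$. As $s>1/2$, the best constants in \eqref{bE}--\eqref{bY} are therefore finite, continuous in $T$, and $O(\e)$ at $T=0$. It suffices to prove that these bounds imply the same bounds with $\e_1/2$.

We apply \eqref{sup} and \eqref{bZ}, and sum separately over $b\le S^{1/2}$, $S^{1/2}<b\le S$ and $b>S$. This gives
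\be\label{decay}
\|\cU\|_{L^2(I_S)L^\infty}\le C\e_1\sum_n\jb n^{q-6N}S^{-1/2}L^{q+1-A}\le C\e_1S^{-1/2}L^{-3}.
\ee
Consequently,
\be\label{L1}
\int_0^T\|\cU\|_\infty\,dt\le C\e_1,\qquad \|\d_tf_{n,b}\|_{L^2(I_S)L^2}\le C\|F\|_{L^2(I_S)L^2}\le C\e_1^2S^{-1/2}.
\ee
By \eqref{energy}, $\|U(t)\|_{H^{N_0}}\le C\e$. This improves \eqref{bE}.

\subsection{Duhamel representation and an upper bound}

By \eqref{profile}, the increment of $f_{n_3,b_3}$ on $I_S$ is
$$\mathcal D(t):=\psi_{b_3}P_{n_3}\int_{\min I_S}^te^{it'\l_3(D)}F(t')\,dt'.$$

\begin{prop}\label{prop:duh}
Let $B:=\max(S,b_3)$. Under \eqref{bE}--\eqref{bY}, there holds
\be\label{goal}
\jb{n_3}^{6N}b_3^{1/2}\|\mathcal D\|_V+\jb{n_3}^{7N}\|\mathcal D\|_{L^\infty L^{3/2}}\le C\e_1^2\,\ell(B)^{-A-2}.
\ee
\end{prop}

\begin{proof}
{\it Step 1: high frequencies.} By \eqref{energy}, $\|\mathcal D\|_V\le C\e_1^2S\jb{n_3}^{1-N_0}$. This proves \eqref{goal} if $B$ is bounded, or if $\jb{n_3}\ge B^\sigma$. From now on $B$ is large and $\jb{n_3}\le B^\sigma$. Then any contribution to $\mathcal D$ with
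\be\label{accept}
b_3^{1/2}\|\cdot\|_V\le C\e_1^2B^{-\kappa}B^{(q+6)\sigma}L^{q+2}
\ee
satisfies \eqref{goal}, by the choice of $\sigma$.

\smallskip
{\it Step 2: the exterior region $b_3>C_0S$.} By duality (see Section \ref{sec:prep}), $\|\mathcal D\|_V\le C\sup|\iint F\bar\phi_3|$. The supremum is over waves $\phi_3$ whose profiles are supported in $\mathrm{supp}\,\psi_{b_3}$, and which satisfy $\|\phi_3\|_{L^\infty L^2}+\|\phi_3\|_{L^4L^3}\lesssim1$.

For $t\le2S$ and $|x|\ge b_3/10$, the kernel of $e^{-it\l(D)}a(D)$ is $O(\jb n|x|^{-k})$ for every $k$, by non-stationary phase. Hence the region $|x|\le b_3/4$ contributes $O(\e_1^2b_3^{-10})$ to the integral. For the same reason, in the region $|x|\ge b_3/4$ we may replace $\cU$ by the sum of the waves with profiles $f_{n,b}$, $b\ge b_3/16$. By \eqref{str} and \eqref{bZ},
$$\|\cU\|_{L^4L^3(|x|\ge b_3/4)}\le C\e_1L^qb_3^{-1/2}.$$
Since $|F|\le C|\cU|^2$, H\"older's inequality gives
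$$b_3^{1/2}\|\mathcal D\|_V\le C\e_1^2\jb{n_3}^qL^{3q}S^{1/4}b_3^{-1/2},$$
which implies \eqref{accept}.

\smallskip
{\it Step 3: the terms which gain a power of $S$.} Now $b_3\le C_0S$, so that $B\sim S$. By \eqref{decay}, the cubic part of $F$ is $O(\e_1^3S^{-1})$ in $L^1L^2$, and satisfies \eqref{accept}.

We expand the quadratic part into products $\phi_1\phi_2$ with profiles $f_{n_i,b_i}$. We may assume $\jb{n_1}\ge\jb{n_2}$, and only the terms with $|n_1+n_2-n_3|\le C$ contribute. By \eqref{bE}, the terms with $\jb{n_1}\ge B^\sigma$ add up to $O(\e_1^2B^{-2})$ in $L^1L^2$.

There remain $O(B^{6\sigma})$ pairs $(n_1,n_2)$. By \eqref{bZ} and \eqref{L1}, the profiles $f_{n_i,b_i}/\e_1$ satisfy all the hypotheses of Proposition \ref{prop:int}. The following contributions satisfy \eqref{accept}.
\begin{itemize}
\item The sum over $b_1b_2\ge S^{7/4}$, by the second bound in (i). This leaves $O(L^2)$ pairs $(b_1,b_2)$.
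\item The pairs with $\bmax\ge S^\eta\bmin$, by the first bound in (i).
\item The pairs with $\bmax\le S^{2\eta}$, by (iii).
\end{itemize}
For the other pairs we have
$$S^\eta\le\bmin\le\bmax\le S^{(7/4+\eta)/2}\le S^{1-\eta}.$$
In particular, $\ell(b_i)^{-A}\le CL^{-A}$ for $i=1,2$.

\smallskip
{\it Step 4: the critical terms.} Suppose first that the interaction is not high-low. Then $\jb{n_2}\ge c\jb{n_1}^{1/3}$, so that (i) and \eqref{bZ} give
$$y_3\le Cz_3\le C\e_1^2\jb{n_1}^{q-8N}L^{q-2A}.$$
We sum over $(b_1,b_2)$ and over $n_1$, using $\jb{n_1}\ge c\jb{n_3}$. The result is at most $C\e_1^2\jb{n_3}^{q+3-8N}L^{q+2-2A}$, which is consistent with \eqref{goal}.

Suppose now that the interaction is high-low, so that $\jb{n_1}\sim\jb{n_3}$. By (iv), the sum of the $y_3$ is bounded by the right-hand side of \eqref{accept}. This takes care of the second term in \eqref{goal}. For the first term, (ii), \eqref{bZ} and \eqref{bY} give
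$$z_3\le C\e_1^2\jb{n_3}^{q-13N/2}\jb{n_2}^{-6N}L^{q-2A}.$$
The sum over $n_2$ and $(b_1,b_2)$ is at most $C\e_1^2\jb{n_3}^{-6N}L^{-A-2}$.
\end{proof}

\subsection{End of the proof}

For every $b$, there holds $\sum_S\ell(\max(S,b))^{-A-2}\le C\ell(b)^{-A-1}$. We add the increments \eqref{goal} to the data \eqref{init}, and obtain \eqref{bZ} and \eqref{bY} with $C\e+C\e_1^2$ in place of $\e_1$. This is at most $\e_1/2$ if $M$ is large and $\e_0$ is small.

Hence the solution is global, and \eqref{bounds} follows from \eqref{bE} and \eqref{L1}. By \eqref{energy} and \eqref{L1}, $F\in L^1([0,\infty),H^{N_0-1})$. Therefore the profiles $f_\alpha(t)$ converge in $H^{N_0-1}$, which is the scattering statement. \qed

\section{Proof of Theorem \ref{th:blow}}\label{sec:blow}

The wave $u_1$ amplifies $u_2$ by parametric resonance, which is the mechanism of \cite{JMR,LT}. We contradict this growth with an a priori bound given by the test function method \cite{MP}.

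\subsection{Preparation}

Since $s<1/2$, we can fix $\beta>1/2$ with $\beta(3/2+s)<1$. Let $\delta>0$ be small and $R:=\delta^{-\beta}$. Define $\gamma>0$ by $|\gamma^2+2i\gamma|=\delta$, so that $0\le\delta/2-\gamma\le\delta^3$. Choose a complex number $e_0$ with $|e_0|=1$ and $(\gamma^2+2i\gamma)e_0=\delta\bar e_0$.

Let $\theta\in C_c^\infty(\{|x|<2\})$, with $0\le\theta\le1$ and $\theta=1$ on $|x|\le1$. Set
$$u_1^a:=\delta e^{2it}\theta(x/R),\qquad u_2^a:=\delta e_0e^{(i+\gamma)t}\theta(2x/R).$$
Then $(\d_t^2+1)u_2^a=u_1^a\bar u_2^a$. We give $(u_1,u_2,u_3)$ the Cauchy data of $(u_1^a,u_2^a,0)$. Their norm is $O(\delta R^{3/2+s})$, which tends to zero with $\delta$.

Let $T:=2|\ln\delta|/\gamma$, and suppose that a $C^2$ solution exists on $[0,T+2]\times\R^3$. The first two equations in \eqref{ex} are successively linear, so that $u_1$ and $u_2$ are smooth and compactly supported in $x$.

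\subsection{Upper bound}

Let $\zeta(t,x):=\zeta_0(t-T)\theta(x/R)$, where $\zeta_0\in C_c^\infty((-1,2))$ is nonnegative and equal to $1$ on $[0,1]$. There holds $|(\Box+1)\zeta^4|\le C\zeta^2$. The third equation in \eqref{ex} gives
$$\iint(u_3^2+|u_2|^2)\zeta^4=\iint u_3\,(\Box+1)\zeta^4\le\iint u_3^2\zeta^4+CR^3.$$
Hence
\be\label{upper}
\int_T^{T+1}\int_{|x|\le R}|u_2|^2\,dx\,dt\le CR^3.
\ee

\subsection{Lower bound}

With $\Lambda:=(4+|\xi|^2)^{1/2}$, we have
$$|\cos(t\Lambda)+2i\Lambda^{-1}\sin(t\Lambda)-e^{2it}|\le C\jb t|\xi|^2.$$
Thus, on $[0,T+2]$,
$$\|u_1-u_1^a\|_\infty\le C\delta TR^{-2}\le C\nu,\qquad \nu:=|\ln\delta|R^{-2}.$$
Note that $\nu T=O(\delta^{2\beta-1}|\ln\delta|^2)$ tends to zero. The difference $r:=u_2-u_2^a$ has zero data and solves
$$\Box r+r=u_1\bar r+\Delta u_2^a+(u_1-u_1^a)\bar u_2^a.$$
Its energy $E:=(\|\d r\|_2^2+\|r\|_2^2)^{1/2}$ satisfies
$$E'\le\tfrac12\|u_1\|_\infty E+C\nu\|u_2^a\|_2\le(\gamma+\delta^3+C\nu)E+C\nu\|u_2^a\|_2.$$
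Since $\|u_2^a(t)\|_2=c\,\delta R^{3/2}e^{\gamma t}$, Gronwall's lemma gives $E(t)\le C\nu T\|u_2^a(t)\|_2$ on $[0,T+2]$.

Now $u_2^a$ is supported in $|x|\le R$, and $e^{\gamma T}=\delta^{-2}$. The left-hand side of \eqref{upper} is therefore at least $c\,\delta^{-2}R^3$. For small $\delta$, this is a contradiction. \qed

\begin{appendix}

\section{Localized waves}\label{app:lin}

For $S=1$, Lemma \ref{lem:lin} reduces to Bernstein's inequality. We assume $S\ge2$, so that $S\le t\le2S$ on $I_S$.

\subsection{Dispersion and step profiles}

After a translation by $tw_j$ and a linear change of variables, $e^{-it\l(D)}$ becomes the standard Klein-Gordon group. The classical bound
$$\|e^{it\jb D}h\|_\infty\le C\jb t^{-3/2}\|h\|_{W^{3,1}}$$
and interpolation with $L^2$ give \eqref{disp}. By the theorem of Keel and Tao \cite{KT}, the same bound implies $\|\phi\|_{L^2L^6}+\|\phi\|_{L^4L^3}\lesssim\|h\|_2$ when $h$ is independent of $t$.

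A {\it step profile} is a finite sum $h=\sum_k\mathbf 1_{J_k}(t)h_k$, with disjoint intervals $J_k\subset I_S$. We set $\|h\|_*^2:=\sum_k\|h_k\|_2^2$. An estimate for $\phi$ in $L^r_t$, $r\ge2$, extends from constant profiles to step profiles, with $\|h\|_*$ in place of $\|h\|_2$. So does an estimate for the product of two waves in $L^2L^2$.

\begin{lem}\label{lem:step}
A continuous profile $h$ is the sum of $O(L)$ step profiles $h^l$ and a remainder $r$, all supported in any set which supports every $h(t)$, with
$$\|h^l\|_*\le\|h\|_V,\qquad\|r\|_{L^2L^2}\le S^{-100}\|h\|_V,\qquad\|r\|_{L^\infty L^2}\le2\|h\|_V.$$
\end{lem}

\begin{proof}
Divide $I_S$ into $2^l$ equal intervals. On each of them, let $g^l$ be the value of $h$ at the left endpoint. Set $h^0:=g^0$ and $h^l:=g^l-g^{l-1}$. The nonzero values of $h^l$ are increments of $h$ over disjoint intervals, hence $\|h^l\|_*\le\|h\|_V$. For the same reason, $\|h-g^l\|_{L^2L^2}^2\le2^{-l}S\|h\|_V^2$. We stop when $2^l\ge S^{201}$.
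\end{proof}

By Bernstein's inequality, the remainder $r$ is harmless in all the estimates below. Thus these estimates extend from step profiles to continuous profiles, with $\|h\|_V$ in place of $\|h\|_*$. In particular, \eqref{str} is proved.

\subsection{Localization along rays}

Let $S^{-1}\le\rho\le1$. We partition frequency space into cubes $Q$ of side $\rho$, with centers $\xi_Q\in\rho\Z^3$. Let $P_Q:=\chi((D-\xi_Q)/\rho)$ and $v_Q:=\nabla\l(\xi_Q)$. Given a wave, we consider only the $O(\rho^{-3})$ cubes for which $P_Qa(D)\ne0$. There holds
\be\label{orth}
\sum_Q\|P_Qh\|_*^2\le C\|h\|_*^2,\qquad\sum_Q\|P_Qg\|_p^p\le C\|g\|_p^p\quad(2\le p\le\infty),
\ee
the second bound following by interpolation between $p=2$ and $p=\infty$.

We call a term {\it negligible} if it is $\lesssim S^{-k}$ for every $k$, relative to the norms of the profiles. A function is {\it concentrated} on a set if it is negligible in $L^2\cap L^\infty$ outside this set. Sums of polynomially many negligible terms are negligible, and we omit such terms from now on.

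\begin{lem}\label{lem:loc}
For $|t|\le2S$, the kernel of $e^{-it\l(D)}a(D)P_Q$ is negligible in $L^1\cap L^\infty$ outside the ball
$$|x-tv_Q|\le L^4(\rho^{-1}+S\rho).$$
The kernel of $P_Q$ is negligible outside $|x|\le L^4\rho^{-1}$.
\end{lem}

\begin{proof}
Put $\xi=\xi_Q+\rho\zeta$. Up to a factor of modulus $c\rho^3$, the first kernel is $\int e^{i\rho(x-tv_Q)\cdot\zeta}\mathcal A(\zeta)\,d\zeta$, where
$$\mathcal A(\zeta)=\chi(\zeta)\,a(\xi)\,e^{-it(\l(\xi)-\l(\xi_Q)-\rho v_Q\cdot\zeta)}.$$
There holds $|\d^k\mathcal A|\le C\jb n\big(C(1+S\rho^2)\big)^{|k|}k!^2$. Let $d:=|x-tv_Q|/(\rho^{-1}+S\rho)$. Integrating by parts about $c\,d^{1/2}$ times, we bound the integral by $C\jb ne^{-cd^{1/2}}$. For $d\ge L^4$, this is $O(\jb nS^{-k}d^{-4})$ for every $k$. The kernel of $P_Q$ is treated in the same way.
\end{proof}

Suppose that $\phi$ has radius $b$ and that
\be\label{scale}
b+\rho^{-1}\le CS\rho.
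\ee
By Lemma \ref{lem:loc}, $P_Q\phi$ is concentrated on the tube
$$\cT_Q:=\{(t,x):\ t\in I_S,\ |x-tv_Q|\le CL^4S\rho\}.$$
By \eqref{symb}, $|v_Q-v_{Q'}|\ge c\jb n^{-3}|\xi_Q-\xi_{Q'}|$. Hence
\be\label{overlap}
\hbox{a ball of radius $CL^4\rho$ contains $\lesssim1$ of the velocities $v_Q$.}
\ee
In particular, each point lies in $\lesssim1$ tubes.

\begin{proof}[Proof of \eqref{sup}]
The first bound follows from \eqref{disp} and $\|h\|_1\le Cb^{3/2}\|h\|_2$. The third follows from \eqref{str} and Bernstein's inequality. These two imply the second, unless $S^{1/2}\le b\le S$. In that case take $\rho=b/S$, which satisfies \eqref{scale}, and a constant profile. Then \eqref{overlap}, Bernstein's inequality and the endpoint Strichartz estimate give
$$\|\phi\|_{L^2L^\infty}^2\lesssim\sum_Q\|P_Q\phi\|_{L^2L^\infty}^2\lesssim\rho\sum_Q\|P_Q\phi\|_{L^2L^6}^2\lesssim\rho\|h\|_2^2.\qedhere$$
\end{proof}

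\subsection{Transversality}

The first part of the next lemma is a local smoothing estimate, as in \cite{KPV}. The second part adapts \cite{Bou}.

\begin{lem}\label{lem:bil}
Let $b_3\le C_0S$. Let $\phi_3$ be a wave with step profile $g$ supported in $b_3/4\le|x|\le4b_3$, or in $|x|\le4$ if $b_3=1$.
\begin{enumerate}
\item[\rm(a)] If $v\in\R^3$, $R\ge L^4S^{1/2}$ and $\cT=\{t\in I_S,\ |x-tv|\le R\}$, then
$$\|\phi_3\|_{L^2(\cT)}^2\lesssim SRb_3^{-1}\|g\|_*^2.$$
\item[\rm(b)] If $\phi_1$ is a wave of radius $b_1$ with step profile $h_1$, then
$$\|\phi_1\phi_3\|_{L^2L^2}\lesssim S^{-1/2}b_1b_3^{-1/2}\|h_1\|_*\|g\|_*.$$
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the profiles are constant and have unit $L^2$ norm.

(a) Let $C_1$ be a large constant. If $b_3\le C_1R$, it suffices to use $\|\phi_3\|_{L^2L^2}^2\lesssim S$. Otherwise, decompose $\phi_3$ with cubes of side $S^{-1/2}$. By Lemma \ref{lem:loc}, $P_Q\phi_3(t)$ is concentrated within distance $2R$ of $tv_Q+\mathrm{supp}\,g$. It is therefore negligible on $\cT$ if $|v_Q-v|\le b_3/(16S)$.

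We group the other cubes into six classes. On $\cT$, this writes $\phi_3$ as a sum of six free waves $\phi^{k,\pm}$, $1\le k\le3$, with $L^2$ norms $\lesssim1$ and spectra in
\be\label{trans}
\big\{\xi:\ \pm(\d_k\l_3(\xi)-v_k)\ge b_3/(64S)\big\}.
\ee
Since $\d_k\l_3$ is monotone in $\xi_k$, the set \eqref{trans} meets each line parallel to the $\xi_k$ axis in an interval. We may thus use $\l_3(\xi)-v\cdot\xi$ as a variable in place of $\xi_k$. Denote by $x'$ the two coordinates other than $x_k$. Plancherel's theorem in $(t,x')$ gives
$$\sup_{x_k}\iint|\phi^{k,\pm}(t,x+tv)|^2\,dt\,dx'\lesssim S/b_3.$$
We conclude by integrating over $|x_k|\le R$.

(b) Suppose first that $b_1\le S^{1/2}$, and take $\rho=1/b_1$. Then \eqref{scale} holds, and $P_Qh_1$ is concentrated on $|x|\le CL^4b_1$. By \eqref{disp},
$$\|P_Q\phi_1\|_{L^\infty L^\infty}\lesssim S^{-3/2}b_1^{3/2}\|P_Qh_1\|_2.$$
Using \eqref{overlap}, and (a) with $R=CL^4S/b_1$, we obtain
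$$\|\phi_1\phi_3\|_{L^2L^2}^2\lesssim\sum_QS^{-3}b_1^3\|P_Qh_1\|_2^2\,\frac{S^2}{b_1b_3}\lesssim\frac{b_1^2}{Sb_3}.$$

Suppose next that $b_1>S^{1/2}$, and let $R=CL^4b_1$. If $b_3\le C_1R$, then $b_3\lesssim b_1$, and the estimate follows from $\|\phi_1\|_{L^2L^\infty}\lesssim(b_1/S)^{1/2}$.

If $b_3>C_1R$, then $b_1\le S$, and we take $\rho=b_1/S$. On each tube $\cT_Q$ we split $\phi_3$ as in (a), with $v=v_Q$. On the spectrum of $P_Q\phi_1$ there holds $\nabla\l_1=v+O(\rho)$, and $\rho$ is small compared with $b_3/S$. Let $\xi$ be in this spectrum and $\xi'-\xi$ in \eqref{trans}. Then the derivative of $\l_1(\xi)+\l_3(\xi'-\xi)$ with respect to $\xi_k$ has a fixed sign and size at least $cb_3/S$. Therefore, integrating over such $\xi$,
$$\sup_{\tau,\xi'}\int\delta_0\big(\tau-\l_1(\xi)-\l_3(\xi'-\xi)\big)\,d\xi\le C\rho^2S/b_3.$$
By Plancherel's theorem and the Cauchy-Schwarz inequality,
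$$\|(P_Q\phi_1)\,\phi^{k,\pm}\|_{L^2L^2}^2\lesssim\rho^2Sb_3^{-1}\|P_Qh_1\|_2^2.$$
We sum over $Q$ with \eqref{orth} and \eqref{overlap}. Since $\rho^2S/b_3=b_1^2/(Sb_3)$, the proof is complete.
\end{proof}

\section{Bounds for the interaction integral}\label{app:int}

In this appendix we prove Proposition \ref{prop:int}. The number $\eta$ is fixed in Section \ref{sec:iii}. Then $\sigma_0$ is chosen small and $S_0$ large, so that the powers of $\fn L$ which appear below are small compared with $S^{\eta/4}$.

\subsection{Preparation}\label{sec:prep}

The integral $\cI$ vanishes at $t=\min I_S$. Testing its increments against an $\ell^2$ sequence in $L^2$, we find
\be\label{dual}
\|\cI\|_V\le C\sup\Big|\iint_{I_S\times\R^3}\phi_1\phi_2\bar\phi_3\,dx\,dt\Big|,\qquad\phi_3=e^{-it\l_3(D)}P_{n_3}g.
\ee
The supremum is over step profiles $g$ supported in $\mathrm{supp}\,\psi_{b_3}$ with $\|g\|_*\le1$. The same holds with any source in place of $\phi_1\phi_2$.

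Let $\rho$ satisfy \eqref{scale} with $b=\bmax$. Decompose $\phi_i=\sum P_{Q_i}\phi_i$, and write
$$\xi_i:=\xi_{Q_i},\qquad v_i:=\nabla\l_i(\xi_i)\quad(i=1,2),\qquad\xi_3:=\xi_1+\xi_2,\qquad v_3:=\nabla\l_3(\xi_3).$$
The product $P_{Q_1}\phi_1\,P_{Q_2}\phi_2$ is negligible unless the two tubes meet, in which case
\be\label{adj}
|v_1-v_2|\le CL^4\rho.
\ee
We call such pairs $(Q_1,Q_2)$ {\it adjacent}. By \eqref{overlap}, each cube belongs to $\lesssim1$ adjacent pairs.

Let $\cI_{Q_1,Q_2}$ be the contribution of an adjacent pair to $\cI$. The product is concentrated on $\cT_{Q_1}$, and its spectrum lies in $\xi_3+[-2\rho,2\rho]^3$. By Lemma \ref{lem:loc}, $\cI_{Q_1,Q_2}(t)$ is concentrated on
\be\label{segment}
\big\{x\in\mathrm{supp}\,\psi_{b_3}:\ |x-t'(v_1-v_3)|\le CL^4S\rho\ \hbox{ for some }t'\in[S,2S]\big\}.
\ee

\subsection{Proof of (i)}

By symmetry we may assume $b_1\le b_2$. By \eqref{dual}, Lemma \ref{lem:step} and Lemma \ref{lem:bil}(b),
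\be\label{basic}
\|\cI\|_V\le C\sup\|\phi_1\phi_3\|_{L^2L^2}\|\phi_2\|_{L^2L^2}\lesssim\bmin b_3^{-1/2}\|h_1\|_V\|h_2\|_V.
\ee
This is the first bound in (i). For step profiles, the same argument gives \eqref{basic} with $\|\cdot\|_*$ in place of $\|\cdot\|_V$ on the right.

If instead we put all three waves in $L^4L^3$, we get $\|\cI\|_V\lesssim S^{1/4}\|h_1\|_V\|h_2\|_V$. As $b_3\le C_0S$, this is the second bound.

\subsection{Proof of (ii)}

Let $R:=\max(S^{1/2},\bmax)$ and $\rho:=R/S$. The key point is that, in a high-low interaction, the output frequency essentially determines the adjacent pair.

Indeed, consider two adjacent pairs, with centers $(\xi_1,\xi_2)$ and $(\xi_1',\xi_2')$, such that $|\xi_3-\xi_3'|\le C\rho$. By \eqref{symb} and \eqref{adj},
$$c\jb{n_2}^{-3}|\xi_2-\xi_2'|\le|v_2-v_2'|\le|v_1-v_1'|+CL^4\rho\le C\jb{n_1}^{-1}|\xi_2-\xi_2'|+CL^4\rho.$$
For large $K$ this gives $|\xi_2-\xi_2'|\lesssim\rho$. Thus each point belongs to $\lesssim1$ of the cubes $\xi_3+[-4\rho,4\rho]^3$.

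For each adjacent pair, let $P_{12}$ be a frequency cut-off adapted to this cube and equal to one on $\xi_3+[-2\rho,2\rho]^3$. Let $\phi_3$ be as in \eqref{dual}. We claim that
$$\|P_{12}\phi_3\|_{L^2(\cT_{Q_1})}^2\lesssim SRb_3^{-1}\|P_{12}g\|_*^2.$$
This is trivial if $b_3\le CL^4R$. Otherwise $P_{12}g$ is concentrated on $b_3/4\le|x|\le4b_3$, since $\rho^{-1}\le R$, and Lemma \ref{lem:bil}(a) applies. By the bounded overlap just established, the sum of the left-hand sides over all adjacent pairs is $\lesssim SR/b_3$.

In the contribution of a pair to \eqref{dual}, we may replace $\phi_3$ by $P_{12}\phi_3$ and integrate over $\cT_{Q_1}$ only. At fixed time, we apply H\"older's inequality with exponents $(3,6,2)$, both in $x$ and in the sum over the pairs, and we use \eqref{orth}. Integrating in time, we obtain
$$\|\cI\|_V\lesssim\|\phi_1\|_{L^\infty L^3}\|\phi_2\|_{L^2L^6}(SR/b_3)^{1/2}.$$
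By \eqref{disp}, $\|\phi_1\|_{L^\infty L^3}\lesssim S^{-1/2}y_1$. By \eqref{str} and \eqref{disp},
$$\|\phi_2\|_{L^2L^6}\lesssim\min\big(b_2^{-1/2},(b_2/S)^{1/2}\big)z_2\le\max(S^{1/2},b_2)^{-1/2}z_2.$$
Hence $z_3\lesssim(\bmax/\bmin)^{1/2}y_1z_2$. The geometric mean of this bound and the first bound in (i) is (ii).

\subsection{Normal form reduction}

From now on, $z_i\le1$ and $\|\d_th_i\|_{L^2L^2}\le S^{-1/2}$ for $i=1,2$. A pair of cubes is called {\it nonresonant} if $|\Omega(\xi_1,\xi_2)|\ge\rho^{1/2}$, where $\Omega$ is the phase \eqref{Omega}. Such pairs are removed by integration by parts in time, as in \cite{Sh,GMS}.

\begin{lem}\label{lem:nf}
Let $S^{-1/100}\le\rho\le S^{-\eta/2}$. The contribution to $\cI$ of any family of nonresonant pairs is $\lesssim S^{-9/10}$ in $L^\infty L^2$.
\end{lem}

\begin{proof}
Since $\nabla\Omega$ is bounded, $|\Omega|\ge\rho^{1/2}/2$ on the support of the cut-offs of a nonresonant pair. Let $\mathcal B$ be the bilinear Fourier multiplier whose symbol is the product of these two cut-offs divided by $i\Omega$. After rescaling by $\rho$, the derivatives of this symbol are $O(\rho^{-1/2})$. Hence the kernel of $\mathcal B$ has norm $O(\rho^{-1/2})$ in $L^1(\R^6)$, and $\mathcal B$ satisfies H\"older's inequality with this constant.

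Let $\dot\phi_i$ be the wave obtained from $\phi_i$ by replacing $h_i$ with $\d_th_i$. Then
$$e^{it\l_3(D)}(P_{Q_1}\phi_1\,P_{Q_2}\phi_2)=\d_t\big(e^{it\l_3(D)}\mathcal B(\phi_1,\phi_2)\big)-e^{it\l_3(D)}\big(\mathcal B(\dot\phi_1,\phi_2)+\mathcal B(\phi_1,\dot\phi_2)\big).$$
By \eqref{disp} and Bernstein's inequality, $\|\phi_i\|_3+\|\phi_i\|_6\lesssim S^{-1/2}$. By \eqref{sup}, $\|\phi_i\|_{L^2L^\infty}\lesssim S^{-1/2}$, and by assumption $\|\dot\phi_i\|_{L^2L^2}\lesssim S^{-1/2}$. Each pair therefore contributes $\lesssim\rho^{-1/2}S^{-1}$. There are $O(\rho^{-6})$ pairs.
\end{proof}

\subsection{Resonant rays and proof of (iii)}\label{sec:iii}

For $i=1,2$, let $\cV_i$ be the ellipsoid $\nabla\l_i(\R^3)$, and let $\Xi_i:\cV_i\to\R^3$ be the inverse of $\nabla\l_i$. On the convex open set $\cV:=\cV_1\cap\cV_2$, define
$$\Xi:=\Xi_1+\Xi_2,\qquad\omega(v):=\Omega(\Xi_1(v),\Xi_2(v)).$$

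\begin{lem}\label{lem:omega}
One of the following holds.
\begin{enumerate}
\item[\rm(a)] There are $C>0$ and $c_*\in(0,1]$ such that $|\{v\in\cV:|\omega(v)|\le\nu\}|\le C\nu^{c_*}$ for all $\nu\in(0,1]$.
\item[\rm(b)] $\nabla\l_3(\Xi(v))=v$ for all $v\in\cV$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\cV$ is not empty. The function $\omega$ is real analytic on $\cV$. It is built from rational operations and square roots, so that it satisfies a nontrivial equation $\sum_kp_k(v)\omega^k=0$ with polynomial coefficients.

If $\omega\not\equiv0$, we can divide by a power of $\omega$ and assume $p_0\not\equiv0$. Then $|\omega|\le\nu$ implies $|p_0|\le C\nu$. The sublevel set estimate for a nonzero polynomial on a bounded set gives (a).

Suppose that $\omega\equiv0$. The matrix $d\Xi$ is symmetric, and differentiation gives
$$0=\nabla\omega=d\Xi\,\big(\nabla\l_3(\Xi(v))-v\big).$$
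By analyticity, (b) follows as soon as $d\Xi$ is invertible at one point.

If $\cV_1\ne\cV_2$, say $\cV_1\not\subset\cV_2$, then the boundary of $\cV$ contains a point of $\cV_1\cap\d\cV_2$. As $v$ tends to this point, $d\Xi_1$ remains bounded. By \eqref{symb}, all eigenvalues of $d\Xi_2=(\nabla^2\l_2(\Xi_2))^{-1}$ tend to infinity in absolute value. So $d\Xi$ is invertible near that point.

If $\cV_1=\cV_2$, the two branches have the same $w$ and $\Gamma$. Denote by $\mu_1,\mu_2$ their masses, counted with the sign of the branch. Then $\Xi_i=\mu_i\Xi_*$, where
$$\Xi_*(v)=\frac{\Gamma^{-1}(v-w)}{\big(1-\Gamma^{-1}(v-w)\cdot(v-w)\big)^{1/2}}$$
is a diffeomorphism. Thus $d\Xi$ is invertible unless $\mu_1+\mu_2=0$. In that case $\Xi=0$ and $\l_1(\Xi_1)+\l_2(\Xi_2)=0$, so that $\omega=\l_3(0)$. This contradicts $\omega\equiv0$, because the masses are nonzero.
\end{proof}

We take $c_*\in(0,1]$ valid for all the triples of branches to which (a) applies, and we fix
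$$\eta:=c_*/3200.$$

Now let $\bmax\le S^{2\eta}$ and $\rho:=S^{-1/100}$. By \eqref{disp},
\be\label{old}
\|\phi_i\|_{L^\infty L^\infty}\lesssim S^{-3/2+2\eta},\qquad\|\phi_i\|_{L^\infty L^2}\lesssim1.
\ee
The same bounds hold for the $P_{Q_i}\phi_i$. By \eqref{symb}, the image under $\nabla\l_i$ of the unit ball centered at $\xi_i$ contains the ball of radius $c\fn^{-3}$ centered at $v_i$. Consequently, for an adjacent pair,
\be\label{near}
|v-v_1|\le CL^4\rho\quad\Longrightarrow\quad v\in\cV\quad\hbox{and}\quad|\Xi_1(v)-\xi_1|+|\Xi_2(v)-\xi_2|\lesssim\rho.
\ee

\smallskip
{\it Case} (b). By \eqref{near}, $|v_1-v_3|\lesssim\rho$ for every adjacent pair. By \eqref{segment}, $\cI$ is negligible unless $b_3\lesssim S\rho$. In that case, \eqref{old} gives
$$z_3\le Cb_3^{1/2}\|\phi_1\phi_2\|_{L^1L^2}\lesssim\rho^{1/2}S^{2\eta}\le S^{-\kappa}.$$

\smallskip
{\it Case} (a). Consider first the adjacent pairs with $|\Omega(\xi_1,\xi_2)|<\rho^{1/2}$. By \eqref{near}, the sum of the corresponding products is concentrated on the set where $|\omega(x/t)|\le2\rho^{1/2}$. At each time, this set has measure $O(S^3\rho^{c_*/2})$. By \eqref{overlap} and \eqref{old}, the sum is pointwise $\lesssim S^{-3+4\eta}$. Its $L^1L^2$ norm is therefore
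$$\lesssim S^{-1/2+4\eta}\rho^{c_*/4}=S^{-1/2-4\eta},$$
and it contributes $\lesssim S^{-4\eta}$ to $z_3$.

The other adjacent pairs are nonresonant. By Lemma \ref{lem:nf}, their contribution to $\cI$ is $\lesssim S^{-9/10}$ in $L^\infty L^2$. By \eqref{old}, its total variation in $L^2$ is $\lesssim\rho^{-6}S^{-1/2+2\eta}\le S^{-2/5}$. The norm $\|\cdot\|_V$ is bounded by a constant times the geometric mean of these two quantities. So these pairs contribute $\lesssim S^{1/2-13/20}$ to $z_3$. This proves (iii).

\subsection{Proof of (iv)}

Let $R:=\max(S/\bmin,\bmax)$, so that $S^{1/2}\le R\le S^{1-\eta}$.

\subsubsection{The case $b_3\ge RS^{\eta/2}$}

By Lemma \ref{lem:step}, we may assume that the $h_i$ are step profiles with $\|h_i\|_*\le b_i^{-1/2}$. Take $\rho:=R/S$, which satisfies \eqref{scale}. Since $\rho^{-1}\le b_i$, the profile $P_{Q_i}h_i$ is concentrated on $|x|\le CL^4b_i$. We may therefore apply \eqref{basic} to each adjacent pair. With the Cauchy-Schwarz inequality and \eqref{orth}, this gives
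$$\sum_{\rm adjacent}\|\cI_{Q_1,Q_2}\|_{L^\infty L^2}\lesssim\bmin b_3^{-1/2}\sum_{\rm adjacent}\|P_{Q_1}h_1\|_*\|P_{Q_2}h_2\|_*\lesssim b_3^{-1/2}.$$
The set \eqref{segment} lies in the ball $|x|\le2b_3$ and within distance $CL^4R$ of a line. Its measure is thus $\lesssim b_3R^2$. By H\"older's inequality,
$$y_3\lesssim(b_3R^2)^{1/6}b_3^{-1/2}=(R/b_3)^{1/3}\le S^{-\eta/6}.$$

\subsubsection{The case $b_3<RS^{\eta/2}$}

Take $\rho:=S^{-\eta/2}$, so that $b_1,b_2,b_3\le S\rho$. By \eqref{adj} and \eqref{segment}, the only pairs which contribute satisfy
$$|v_1-v_2|+|v_1-v_3|\le CL^4\rho.$$
For these pairs, $\xi_3\cdot v_3-\xi_1\cdot v_1-\xi_2\cdot v_2=O(\fn L^4\rho)$. Writing $\tau_i:=\l_i(\xi_i)-\xi_i\cdot v_i$, we obtain
$$\Omega(\xi_1,\xi_2)=\tau_3-\tau_1-\tau_2+O(\fn L^4\rho).$$
By \eqref{symb}, $|\tau_2|\ge c\jb{n_2}^{-1}$ and $|\tau_1|+|\tau_3|\le C\jb{n_1}^{-1}$. As the interaction is high-low and $K$ is large, it follows that
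$$|\Omega(\xi_1,\xi_2)|\ge c\,\fn^{-1}\ge\rho^{1/2}.$$
All these pairs are nonresonant, and Lemma \ref{lem:nf} gives
$$y_3\le Cb_3^{1/2}\|\cI\|_{L^\infty L^2}\lesssim S^{-2/5}.$$
This completes the proof of Proposition \ref{prop:int}. \qed

\end{appendix}

\begin{thebibliography}{99}

\bibitem{Bou} J. Bourgain, {\it Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. 1998, 253--283.

\bibitem{Deng} Y. Deng, {\it Multispeed Klein-Gordon systems in dimension three}, Int. Math. Res. Not. 2018, 6070--6144.

\bibitem{Ger} P. Germain, {\it Global existence for coupled Klein-Gordon equations with different speeds}, Ann. Inst. Fourier 61 (2011), 2463--2506.

\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, {\it Global solutions for 3D quadratic Schr\"odinger equations}, Int. Math. Res. Not. 2009, 414--432.

\bibitem{GH} J. Ginibre, N. Hayashi, {\it Almost global existence of small solutions to quadratic nonlinear Schr\"odinger equations in three space dimensions}, Math. Z. 219 (1995), 119--140.

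\bibitem{HHK} M. Hadac, S. Herr, H. Koch, {\it Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{Hor} L. H\"ormander, {\it Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{HKM} T. Hughes, T. Kato, J. Marsden, {\it Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. 63 (1977), 273--294.

\bibitem{II} M. Ikeda, T. Inui, {\it Small data blow-up of $L^2$ or $H^1$-solution for the semilinear Schr\"odinger equation without gauge invariance}, J. Evol. Equ. 15 (2015), 571--581.

\bibitem{IP} A. Ionescu, B. Pausader, {\it Global solutions of quasilinear systems of Klein-Gordon equations in 3D}, J. Eur. Math. Soc. 16 (2014), 2355--2431.

\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, {\it Transparent nonlinear geometric optics and Maxwell-Bloch equations}, J. Differential Equations 166 (2000), 175--250.

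\bibitem{KT} M. Keel, T. Tao, {\it Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, {\it Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991), 33--69.

\bibitem{KMMV} R. Killip, S. Masaki, J. Murphy, M. Visan, {\it Large data mass-subcritical NLS: critical weighted bounds imply scattering}, NoDEA 24 (2017), article 38.

\bibitem{Kl} S. Klainerman, {\it Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985), 631--641.

\bibitem{Lu} Y. Lu, {\it Higher-order resonances and instability of high-frequency WKB solutions}, J. Differential Equations 260 (2016), 2296--2353.

\bibitem{LT} Y. Lu, B. Texier, {\it A stability criterion for high-frequency oscillations}, M\'em. Soc. Math. Fr. 142 (2015).

\bibitem{MP} E. Mitidieri, S. Pohozaev, {\it A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. 234 (2001).

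\bibitem{NO} K. Nakanishi, T. Ozawa, {\it Remarks on scattering for nonlinear Schr\"odinger equations}, NoDEA 9 (2002), 45--68.

\bibitem{Sch} T. Schottdorf, {\it Global existence without decay for quadratic Klein-Gordon equations}, arXiv:1209.1518.

\bibitem{Sh} J. Shatah, {\it Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem{Zhu} X. Zhu, {\it A blowup solution of multispeed Klein-Gordon system in space dimension two with small initial data}, arXiv:2402.03727.

\end{thebibliography}

\end{document}
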